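# On the interior Bernoulli problem in convex planar domains: convexity and exact multiplicity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We count the solutions of the interior Bernoulli free boundary problem in an arbitrary bounded convex planar domain. There is no solution below the Bernoulli constant, exactly one at it, and exactly two above it. No regularity or connectedness is required of the free boundary. This confirms, in the plane, the multiplicity conjectured by Flucher and Rumpf. For the $p$-Laplacian, $1<p<\infty$, we obtain the same count among convex solutions.

## 1. Introduction

For a bounded convex open set $\Omega\subseteq\mathbb R^2$, $1<p<\infty$, and $Q>0$, the interior Bernoulli problem asks for a non-empty compact set $K\subseteq\Omega$ and a function $u\in C(\overline\Omega)$ such that
$$
\begin{cases}
\Delta_p u=0 & \text{in }\Omega\setminus K,\\
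u=0 \text{ on }\partial\Omega,\quad u=1 & \text{on }K,\\
|\nabla u(x)|\to Q & \text{as }\operatorname{dist}(x,K)\to0^+ .
\end{cases}\tag{1.1}
$$
We call $K$ a *solution*. It is a *convex solution* if it is convex with non-empty interior.

If $\Omega$ is the unit disc and $p=2$, the concentric disc of radius $r$ is a solution precisely when $r\log(1/r)=1/Q$. There are zero, one, or two such radii, according as $Q<\mathrm e$, $Q=\mathrm e$, or $Q>\mathrm e$. Flucher & Rumpf [9] conjectured that the same picture holds in every convex domain. The purpose of this paper is to establish this count in the plane.

### 1.1. Known results: a quick review.

The interior problem in convex domains was studied by Acker [1], and the convexity of its free boundary by Henrot & Shahgholian [12]. In [13] the latter authors proved that a convex solution exists if and only if $Q$ is at least a threshold $Q_*$, the *Bernoulli constant* of $\Omega$. Uniqueness of the convex solution at $Q=Q_*$ is due to Cardaliaguet & Tahraoui [7] for $p=2$, and to Bianchini & Salani [5] for general $p$. The results of [5, 7, 13] hold in every dimension.

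Above the threshold, comparison methods produce the largest solution. The smaller solutions, called *hyperbolic* in [9], are saddle points of the energy and escape those methods. Henrot & Onodera [11] constructed local families of them near a given non-degenerate one. To the best of our knowledge, no upper bound on the number of solutions was known for $Q>Q_*$ in a general convex domain, even for convex solutions in the plane with $p=2$.

A question of the same type, uniqueness for the Lane–Emden problem in convex planar domains, was recently settled in [4, 8]. We do not use these results.

### 1.2. Main results.

**Theorem 1.1.** *Let $\Omega\subseteq\mathbb R^2$ be a bounded convex open set and let $p=2$. There exists $Q_*>0$ such that (1.1) has no solution for $Q<Q_*$, exactly one for $Q=Q_*$, and exactly two for $Q>Q_*$. In the last case, one solution lies in the interior of the other.*

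Theorem 1.1 follows at once from the next two statements. We write $\ell_\Omega$ for the perimeter of $\Omega$.

**Theorem 1.2.** *Let $\Omega$ be as above and $1<p<\infty$. For every $\ell\in(0,\ell_\Omega)$ there is exactly one pair $(K_\ell,Q(\ell))$ such that $K_\ell$ has perimeter $\ell$ and is a convex solution of (1.1) with $Q=Q(\ell)$. Moreover:*

1. *$K_\ell$ and $Q(\ell)$ depend continuously on $\ell$, and $Q(\ell)\to+\infty$ at both ends of $(0,\ell_\Omega)$;*
2. *for some $\ell_*$, the function $Q$ is strictly decreasing on $(0,\ell_*]$ and strictly increasing on $[\ell_*,\ell_\Omega)$;*
3. *if $\ell_1<\ell_2$ and $Q(\ell_1)=Q(\ell_2)$, then $K_{\ell_1}\subseteq\operatorname{int}K_{\ell_2}$;*
4. *if $p=2$, then $|K_\ell|/\ell$ is non-decreasing. In particular, each area in $(0,|\Omega|)$ is attained exactly once.*

**Theorem 1.3.** *Let $\Omega$ be as above and $p=2$. Then every solution of (1.1) is a convex body whose boundary is analytic with positive curvature.*

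Our argument involves a $P$-function, as does that of Antonini, Ciraolo & Gatti [3]. Set $a(\xi)=|\xi|^{p-2}\xi$, $A=Da(\nabla u)$, $W=\nabla[a(\nabla u)]$, and $P=|\nabla u|^p$. For a $p$-harmonic function $W$ is traceless. Away from critical points, the counterpart of the identity in [3, Section 5] is
$$
\operatorname{div}(A\nabla P)=p\operatorname{tr}W^2=-2p\det W\ge0. \tag{1.2}
$$
In [3], such an identity forces $P$ to be constant. Here $P$ is constant only on the free boundary. However, in the plane the right-hand side of (1.2) is a Jacobian, and this lets us use $P$ and the direction of $\nabla u$ as coordinates.

In these coordinates the free boundary is a fixed circle and $\Omega$ becomes an obstacle. The idea of a variational inequality in the hodograph plane goes back to Brezis & Stampacchia [6]. The quadratic form arising here has exactly one negative direction, which leads to a count in the spirit of Ambrosetti & Prodi [2]. An analogous count for minimal annuli is due to Meeks & White [17].

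For Theorem 1.3, the constancy of $P$ on $\partial K$ kills the periods of a closed form. This produces a minimal surface, as in Traizet [20], together with its López–Ros deformation [16]. We then follow the strategy of Ros [19], propagating along the deformation the property of bounding an immersed solid. We give a complete proof of the version that we need.

### 1.3. Open problems.

Our proofs are two-dimensional, and the count remains open in higher dimensions. For $p\ne2$ we do not exclude non-convex solutions. Finally, the smaller solutions are expected to be nested as $Q$ varies [9, 11]. We prove only that their perimeters, and their areas when $p=2$, are monotone.

### 1.4. Structure of the paper.

Section 2 sets up the hodograph variables. In Section 3 we identify convex solutions with solutions of an obstacle problem. Theorem 1.2 is proved in Section 4 and Theorem 1.3 in Section 5. A continuation lemma is deferred to Appendix A.

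## 2. The $P$-function as a coordinate

From now on we assume $0\in\Omega$, set $\Lambda=1/Q$, and multiply $u$ by $\Lambda$. Thus $u=\Lambda$ on $K$ and $|\nabla u|\to1$ at $K$. We call $\Lambda$ the *height* of the solution.

We write $e=(\cos\theta,\sin\theta)$ and $e^\perp=\partial_\theta e$. The support function of a convex set $K$ is denoted by $h_K$, and $h=h_\Omega$. Support functions are viewed both as $1$-homogeneous functions and as functions of $\theta$.

### 2.1. The Legendre transform.

Let $u$ be smooth, with $\nabla u\neq0$ and $\det D^2u\ne0$. Locally, put
$$
\xi=-\nabla u=\rho e,\qquad \tau=\log\rho=\tfrac1p\log P,\qquad w(\xi)=\langle x,\xi\rangle+u(x).
$$
Then
$$
\nabla w=x,\qquad D^2w=-(D^2u)^{-1},\qquad u=w-w_\tau. \tag{2.1}
$$
The equation $\Delta_pu=0$ reads $(p-1)D^2u(e,e)+D^2u(e^\perp,e^\perp)=0$. By (2.1), it is equivalent to
$$
D^2w(e,e)+(p-1)D^2w(e^\perp,e^\perp)=0, \tag{2.2}
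$$
that is, to $Lw=0$, where
$$
Lw=\partial_\tau\big(\mathrm e^{(p-2)\tau}w_\tau\big)+(p-1)\mathrm e^{(p-2)\tau}w_{\theta\theta}.
$$
If $Lw=0$, then also $Lw_\tau=0$.

### 2.2. The quadratic form.

We identify the punctured unit disc $\mathbb D^*$ with the cylinder $\{\tau<0\}$, endowed with $d\tau\,d\theta$. Let $S=\{\tau=0\}$, and let $\bar w$ be the mean of $w$ on $S$. Define
$$
\mathcal D(w,\zeta)=\int_{\mathbb D^*}\big(w_\tau\zeta_\tau+(p-1)w_\theta\zeta_\theta\big)\mathrm e^{(p-2)\tau},
$$
$$
\mathcal B(w,\zeta)=\mathcal D(w,\zeta)-\int_Sw\zeta,\qquad \mathcal B_0(w,\zeta)=\mathcal B(w,\zeta)+2\pi\bar w\bar\zeta .
$$
Let $\mathcal X$ be the Hilbert space of functions that are $H^1$ on bounded parts of the cylinder and have finite norm $\|w\|^2=\mathcal D(w,w)+\int_Sw^2$. It contains all Lipschitz functions on the disc.

**Lemma 2.1.** *Write $w\in\mathcal X$ as $w=\bar w+\langle z,\xi\rangle+w^\perp$, where $w^\perp|_S$ is orthogonal to $1,\cos\theta,\sin\theta$. Then $\mathcal B_0(w,w)\ge c_p\|w^\perp\|^2$ for some $c_p>0$. The form $\mathcal B_0$ vanishes exactly on the affine functions of $\xi$.*

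*Proof.* For $k\geq 1$, let $\gamma_k$ be the positive root of $\gamma^2+(p-2)\gamma=(p-1)k^2$. Then $1=\gamma_1<\gamma_2<\cdots$. An integration by parts gives
$$
\int_{-\infty}^0\big(f'^2+(p-1)k^2f^2\big)\mathrm e^{(p-2)\tau}=\gamma_kf(0)^2+\int_{-\infty}^0(f'-\gamma_kf)^2\mathrm e^{(p-2)\tau}
$$
whenever the left-hand side is finite. Expanding in Fourier series, we see that $\mathcal B_0\ge0$ and that $\mathcal B_0$ vanishes on affine functions. We also get $\mathcal D(w^\perp,w^\perp)\ge\gamma_2\int_S(w^\perp)^2$. Since $\mathcal B_0(w,w)=\mathcal B(w^\perp,w^\perp)$ and $\gamma_2>1$, the estimate follows. ∎

We also need an elementary fact on convex sets.

**Lemma 2.2.** *Let $K\subseteq\overline\Omega$ be non-empty, compact and convex, and suppose that $h_K+h_K''=0$ on $\{h_K<h\}$. Then $K$ is a point or $K=\overline\Omega$.*

*Proof.* The length measure $h_K+h_K''$ is supported in $\{h_K=h\}$. If $K$ were a segment, $\Omega$ would have zero width in the normal direction. If $K$ has interior points, it is the intersection of its supporting half-planes with normals in the support of that measure. All these half-planes contain $\Omega$. ∎

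## 3. An equivalent obstacle problem

Let $\mathcal K=\{w\in\mathcal X: w\le h\}$. We consider the variational inequality
$$
w\in\mathcal K,\qquad \mathcal B(w,\zeta)+\Lambda\int_S\zeta\ge0\quad\text{whenever } w+\zeta\in\mathcal K. \tag{3.1}
$$

### 3.1. From convex solutions to the obstacle problem.

Let $K$ be a convex solution of height $\Lambda$. By a theorem of Lewis [15] on $p$-capacitary functions of convex rings, $u$ is analytic in $\Omega\setminus K$ and its gradient does not vanish there. Moreover, its level curves are convex with positive curvature.

Let $h^t$ be the support function of $\{u\ge t\}$ for $0<t\le\Lambda$, and set $h^0=h$. This family is continuous on $[0,\Lambda]$. Define
$$
w(\xi)=\min_{0\le t\le\Lambda}\big(h^t(\xi)+t\big),\qquad |\xi|\le1. \tag{3.2}
$$

**Proposition 3.1.** *The function $w$ solves (3.1) and has the following properties.*

1. *$h_K\le w\le h_K+\Lambda$, and $w=h_K+\Lambda$ on $S$.*
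2. *The set $\mathcal A=\{w<h\}\subseteq\mathbb D^*$ is connected, and $Lw=0$ in $\mathcal A$. The function $w-w_\tau$ tends to $\Lambda$ at $S$ and to $0$ at the rest of the boundary of $\mathcal A$ in $\mathbb R^2$.*
3. *$w(\rho e)/\rho$ increases to $h(e)$ as $\rho\downarrow0$.*
4. *There is no line through the origin outside which $Lw=0$.*

*Proof.* The outer normal angle $\theta$ of the level curves and the level $t$ are global coordinates on $\Omega\setminus K$. Write $\rho(\theta,t)=|\nabla u|$, so that $\partial_th^t=-1/\rho(\theta,t)$.

Since $D^2u(e^\perp,e^\perp)<0$, the equation gives $\det D^2u<0$. In other words, the inequality in (1.2) is strict. By (2.1), in the local hodograph coordinates,
$$
\partial_\rho u=\rho\,\frac{D^2u(e^\perp,e^\perp)}{\det D^2u}>0 .
$$
Hence $t\mapsto\rho(\theta,t)$ increases strictly from some $g(\theta)\ge0$ to $1$. Thus $-\nabla u$ maps $\Omega\setminus K$ diffeomorphically onto $\{g(\theta)<\rho<1\}$.

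The $t$-derivative of $\rho h^t(\theta)+t$ is $1-\rho/\rho(\theta,t)$. If $\rho\le g(\theta)$, the minimum in (3.2) is therefore attained at $t=0$, and $w=h$. Otherwise it is attained where $\rho(\theta,t)=\rho$. In that case $w<h$, and $w$ is the Legendre transform of Section 2.1. Together with (3.2), this proves (1)–(3).

If (4) failed, then by (3) we would have $h+h''=0$ away from two antipodal directions. This is impossible, because $\Omega$ is open.

It remains to prove (3.1). Define $w^\varepsilon$ by restricting the minimum in (3.2) to $t\ge\varepsilon$. These functions are equi-Lipschitz on the disc, and converge to $w$ uniformly and weakly in $\mathcal X$. They are $C^1$ and piecewise smooth in $\mathbb D^*$. In $\{\rho>\rho(\theta,\varepsilon)\}$ we have $w^\varepsilon=w$. In the complement, $w^\varepsilon=h^\varepsilon+\varepsilon$ is convex. Hence $Lw^\varepsilon\ge0$, and Green's formula gives
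$$
\mathcal B(w^\varepsilon,\zeta)+\Lambda\int_S\zeta=-\int_{\mathbb D^*}\zeta\,Lw^\varepsilon\qquad\text{for all }\zeta\in\mathcal X. \tag{3.3}
$$
There is no contribution from $\tau=-\infty$. Indeed, $|w^\varepsilon_\tau|\le C\mathrm e^\tau$, while $\|\zeta(\tau,\cdot)\|_{L^2}^2\le C\big(1+\int_\tau^0\mathrm e^{(2-p)s}ds\big)$.

Taking $\zeta=1$ shows that $\int Lw^\varepsilon=\int_Sh_K$ does not depend on $\varepsilon$. If $w+\zeta\le h$, then $\zeta\le h-w\le o(1)$ uniformly on the support of $Lw^\varepsilon$. Letting $\varepsilon\to0$ in (3.3) yields (3.1). ∎

### 3.2. From the obstacle problem to convex solutions.

**Proposition 3.2.** *Let $w$ solve (3.1) with $\Lambda>0$. Then $w$ is smooth up to $S$ in a neighbourhood of $S$, and it is given by (3.2) for a convex solution of height $\Lambda$.*

*Proof.* By the interior theory of the obstacle problem with a continuous obstacle [10, Chapter 3], $w$ is continuous in $\mathbb D^*$ and $Lw\ge0$. Moreover, $Lw=0$ in the open set $\mathcal A=\{w<h\}$. Let $\mathcal Z=\mathbb D^*\setminus\mathcal A$.

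*Step 1. There is no contact near $S$.* After a rotation, it suffices to work near $(\tau,\theta)=(0,0)$. Put
$$
\vartheta=\frac{\theta}{\sqrt{p-1}},\qquad r^2=\tau^2+\vartheta^2,\qquad v=w-h(e_1)\xi_1+\frac\Lambda2\int_0^\tau \mathrm e^{(2-p)s}ds .
$$
Let $r_0$ be small, and let $\zeta\ge0$ vanish for $r\geq r_0$. Testing (3.1) with $-\zeta$ and using $w\le h$, we get
$$
\mathcal D(v,\zeta)\le\int_S\Big(h-h(e_1)\cos\theta-\frac\Lambda2\Big)\zeta\le0 .
$$
So $v$ is a subsolution in the half-disc $\{r<r_0\}$, with a Neumann condition on $S$. Since $h$ is Lipschitz and homogeneous, we also have $v\le M_0|\vartheta|-c|\tau|$ there, with $c=\Lambda/4$.

For $\vartheta>0$, consider
$$
b=M\vartheta+\frac{2c}\pi\Big(\vartheta\log\frac r{r_0}-\tau\arctan\frac\tau\vartheta\Big)-\frac{c|p-2|}2\vartheta^2 .
$$
The bracket is harmonic in $(\tau,\vartheta)$, and $b_\tau=-\frac{2c}\pi\arctan(\tau/\vartheta)$. Hence $Lb\le0$, and $b_\tau=0$ on $S$. For $M$ large, $b\ge M_0\vartheta-c|\tau|$ on $\{\vartheta=0\}$ and on $\{r=r_0\}$. Comparison in each quarter-disc gives $v\le b(\tau,|\vartheta|)$.

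If $r_1$ is small, this barrier is negative on the closed semicircle $\{r=r_1\}$. By the maximum principle, $v$ is bounded above by a negative constant in $\{r<r_1\}$. Thus $h-w$ has a positive lower bound near $(0,0)$, and hence near $S$.

Consequently, near $S$ the function $w$ solves $Lw=0$ with the Robin condition $w-w_\tau=\Lambda$. It is therefore smooth up to $S$.

*Step 2. The function $U=w-w_\tau$.* For $\delta>0$, let $T_\delta w(\tau,\theta)=\mathrm e^\delta w(\tau-\delta,\theta)$. The obstacle is homogeneous. Hence both $v=w$ and $v=T_\delta w$ belong to $\mathcal K$ and satisfy $\mathcal D(v,\zeta)\ge0$ whenever $v+\zeta\in\mathcal K$ and $\zeta=0$ on $S$.

On $S$ we have $T_\delta w-w=\delta(\Lambda+o(1))$ as $\delta\to0$. Test the two inequalities with $\pm(T_\delta w-w)_-$ and with $\pm\big(T_\delta w-w-\max_S(T_\delta w-w)\big)_+$. This gives
$$
0\le U^\delta:=\frac{T_\delta w-w}\delta\le\Lambda+o(1)\quad\text{in }\mathbb D^* .
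$$
In particular, $w/\rho$ is non-increasing in $\rho$. Hence $\mathcal Z$ is a union of half-lines $\{\tau\le\tau_0,\ \theta=\theta_0\}$, the set $\mathcal A$ is connected, and $U^\delta=0$ on $\mathcal Z$.

The set $\mathcal Z$ is not empty. Otherwise the angular mean of $w$ would solve $f''+(p-2)f'=0$. It would also be $O(\mathrm e^\tau)$, because $w(e)\le w(\rho e)/\rho\le h(e)$. This forces $f\equiv0$, contradicting $f(0)-f'(0)=\Lambda$.

Fix a half-line in $\mathcal Z$, say at $\theta=\pm\pi$. The functions $U^\delta$ are uniformly bounded non-negative subsolutions that vanish on it. Segments are regular for the planar Dirichlet problem, so $U^\delta$ tends to $0$ at each point of the half-line, uniformly in $\delta$. The same holds as $\tau\to-\infty$, by comparison with
$$
\big(C\mathrm e^{\gamma_+\tau}+\varepsilon \mathrm e^{\gamma_-\tau}\big)\cos(\theta/4),\qquad |\theta|<\pi,
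$$
where $\gamma_-<0<\gamma_+$ solve $\gamma^2+(p-2)\gamma=(p-1)/16$, and $\varepsilon\downarrow0$.

Since $U^\delta\to U$ in $\mathcal A$, the function $U$ extends continuously by zero to $\mathcal Z\cup\{0\}$. It solves $LU=0$ in $\mathcal A$ and equals $\Lambda$ on $S$. The maximum principle gives $0<U<\Lambda$ in $\mathcal A$, as well as $U(\tau-\delta,\theta)\le U(\tau,\theta)$. The strong maximum principle and Hopf's lemma then yield
$$
U_\tau>0\quad\text{in }\mathcal A\cup S. \tag{3.4}
$$

*Step 3. Going back to $u$.* We have $U_\tau=-\rho^2D^2w(e,e)$. Thus (2.2) and (3.4) give $D^2w(e^\perp,e^\perp)>0$ and $\det D^2w<0$ in $\mathcal A\cup S$.

For $0<t\le\Lambda$, the set $\{U=t\}$ is a smooth graph $\rho=\rho(\theta,t)$. Define
$$
h^t(\theta)=\max_{0<\rho\le1}\frac{w(\rho e)-t}\rho .
$$
The $\rho$-derivative of the quotient is $(t-U)/\rho^2$, so the maximum is attained at $\xi=\rho(\theta,t)e$. With $x=\nabla w(\xi)$, we obtain
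$$
x=h^te+(h^t)'e^\perp,\qquad \partial_th^t=-\frac1\rho,\qquad \big(h^t+(h^t)''\big)e^\perp=D^2w\,\partial_\theta\xi\ne0 .
$$
At $t=\Lambda$ we have $h^t+(h^t)''=D^2w(e^\perp,e^\perp)>0$. By continuity, this quantity is positive for all $t$. Hence the $h^t$ are the support functions of smooth, strictly convex bodies $K^t$, which decrease strictly with $t$.

Let $\Omega_0=\bigcup_tK^t$ and $K=K^\Lambda$. Set $u=t$ on $\partial K^t$ and $u=\Lambda$ on $K$. Then $\nabla u=-\xi$, and $w|_{\mathcal A}$ is the Legendre transform of $u$. By Section 2.1, $K$ is a convex solution of height $\Lambda$ in $\Omega_0$.

Finally,
$$
h_{\Omega_0}=\lim_{\delta\to\infty}T_\delta w\le h,
$$
and the limit is increasing. In the open sector where $h_{\Omega_0}<h$ we have $w<h$, so $LT_\delta w=0$ there. Passing to the limit and applying Lemma 2.2, we find $\Omega_0=\Omega$. Since $w=h$ outside $\mathcal A$, formula (3.2) holds. ∎

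## 4. Exact multiplicity of convex solutions

### 4.1. The upper bound.

**Proposition 4.1.** *For each $\Lambda>0$ there are at most two convex solutions of height $\Lambda$. If there are two, one lies in the interior of the other.*

*Proof.* Let $w_i$ correspond through (3.2) to distinct convex solutions $K_i$ of height $\Lambda$. Put $\mathcal A_i=\{w_i<h\}$ and $E_i(\zeta)=\mathcal B(w_i,\zeta)+\Lambda\int_S\zeta$. By (3.1),
$$
E_i(\zeta)\le0\ \text{ if }\zeta\ge0,\qquad E_i(\zeta)=0\ \text{ if }0\le\zeta\le h-w_i. \tag{4.1}
$$

*Step 1. Any two solutions are ordered.* Let $d=w_2-w_1$. By (4.1),
$$
\mathcal B(d_+,d_+)=E_2(d_+)-E_1(d_+)\le0,
$$
and likewise $\mathcal B(d_-,d_-)\le0$.

Suppose that neither $d_+$ nor $d_-$ vanishes identically. These inequalities then show that both have a non-zero trace on $S$. Choose $\beta>0$ such that $\zeta=d_+-\beta d_-$ has $\bar\zeta=0$. Since $\mathcal B(d_+,d_-)=0$, we get $\mathcal B_0(\zeta,\zeta)\le0$. By Lemma 2.1, $\zeta=\langle z,\xi\rangle$ with $z\ne0$.

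So $d$ is linear on each of the two half-discs $\{\pm\langle z,\xi\rangle>0\}$. Where $d>0$ we have $w_1<h$, and hence $Lw_1=0$. Where $d<0$ we have $w_2<h$, and hence $Lw_1=Lw_2=0$. This contradicts Proposition 3.1(4).

We may therefore assume that $d\ge0$. Near $S$ we have $Ld=0$. On $S$ we have $d_\tau=d=h_{K_2}-h_{K_1}\not\equiv0$. By Hopf's lemma $d>0$ on $S$, that is, $K_1\subseteq\operatorname{int}K_2$.

*Step 2. There is no third solution.* Suppose that $w_1\le w_2\le w_3$ are distinct, and set $d=w_2-w_1$ and $d'=w_3-w_2$. As above, $\mathcal B(d,d)\le0$ and $\mathcal B(d',d')\le0$. By (4.1), we also have
$$
\mathcal B(d,d')=E_2(d')-E_1(d')=0 .
$$
Choose $\beta>0$ such that $d-\beta d'$ has zero mean on $S$. By Lemma 2.1 this function is linear. It vanishes on $\{w_1=h\}$, which is not contained in a line through the origin, by Proposition 3.1(4). Hence $d=\beta d'$.

It follows that $d=0$ wherever $w_2=h$, so $\mathcal A_1=\mathcal A_2$. By Proposition 3.1(2), the function $d-d_\tau$ solves $L(d-d_\tau)=0$ in $\mathcal A_1$ and tends to zero at its whole boundary. It therefore vanishes. Since $d=0$ outside $\mathcal A_1$, the quotient $d/\rho$ does not depend on $\rho$. Proposition 3.1(3) now gives $d=0$, a contradiction. ∎

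### 4.2. Proof of Theorem 1.2.

*Step 1. A convex minimization problem.* For $\ell>0$, let
$$
\mathcal F_\ell(w)=\tfrac12\mathcal B_0(w,w)-\ell\bar w .
$$
This functional is convex by Lemma 2.1. Hence $w$ minimizes $\mathcal F_\ell$ on $\mathcal K$ if and only if it solves (3.1) with
$$
\Lambda=\bar w-\frac\ell{2\pi}. \tag{4.2}
$$
When $w$ comes from a convex solution $K$, identity (4.2) says that $\ell=\int_Sh_K$, which is the perimeter of $K$.

On $\mathcal K$ we have $\bar w\le\bar h=\ell_\Omega/2\pi$. An upper bound on $\mathcal F_\ell$ therefore bounds $w^\perp$ and $\bar w$. It also bounds the linear part of $w$, since $\|h-w\|_{L^1(S)}=2\pi(\bar h-\bar w)$. So a minimizer $w_\ell$ exists.

Two minimizers differ by an affine function, by Lemma 2.1. As they have the same energy, they have the same mean. Thus (4.2) defines a function $\Lambda(\ell)$. It is continuous, since minimizers are bounded locally uniformly in $\ell$ and their weak limits are minimizers.

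*Step 2. We have $\Lambda(\ell)>0$ on $(0,\ell_\Omega)$.* The set $I=\{\ell\in(0,\ell_\Omega):\Lambda(\ell)>0\}$ is open. We show that it is non-empty and relatively closed.

The function $m(\ell)=\min_{\mathcal K}\mathcal F_\ell$ is concave, has derivative $-\bar w_\ell$, and satisfies $m(0^+)=0$. If $I$ were empty, we would have $m(\ell)\ge-\ell^2/4\pi$ on $(0,\ell_\Omega)$. On the other hand,
$$
\mathcal B(h,h)=-\frac{p-1}p\int_S(h^2-h'^2)=-\frac{2(p-1)}p|\Omega|<0,
$$
and so $\mathcal F_\ell(\ell h/\ell_\Omega)<-\ell^2/4\pi$. Hence $I\ne\emptyset$.

Suppose now that $\ell_j\in I$, $\ell_j\to\ell\in(0,\ell_\Omega)$, and $\Lambda(\ell)=0$. Along a subsequence, the convex solutions given by Proposition 3.2 converge to a convex set $K$ of perimeter $\ell$. By Proposition 3.1(1), $w_{\ell_j}\to h_K$ uniformly. Therefore $Lh_K=0$ on $\{h_K<h\}$. Lemma 2.2 gives $\ell\in\{0,\ell_\Omega\}$, a contradiction.

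*Step 3. Proof of (1)–(3).* By Step 2 and Proposition 3.2, each $\ell\in(0,\ell_\Omega)$ is the perimeter of a convex solution $K_\ell$, with $Q(\ell)=1/\Lambda(\ell)$. By Proposition 3.1 and Step 1, every convex solution of perimeter $\ell$ has height $\Lambda(\ell)$. It must equal $K_\ell$, since otherwise one of the two would lie in the interior of the other. The continuity of $K_\ell$ follows from that of $w_\ell|_S$ in $L^2(S)$.

As $\ell\to\ell_\Omega$, we have $\Lambda(\ell)\le(\ell_\Omega-\ell)/2\pi\to0$. As $\ell\to0$, we have $\mathcal B_0(w_\ell,w_\ell)\le2\ell\bar h\to0$ and $0<\bar w_\ell\le\bar h$. So $w_\ell$ is bounded, and each of its weak limits is an affine function below $h$. Such a function has non-positive mean, whence $\Lambda(\ell)\to0$. This proves (1).

Let $\ell_*$ be a maximum point of $\Lambda$. Every value in $(0,\Lambda(\ell_*))$ is attained on both sides of $\ell_*$. By Proposition 4.1, it is attained exactly once on each side. The maximum is attained only once, since otherwise some value would be attained three times. This proves (2), and (3) is contained in Proposition 4.1.

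*Step 4. Proof of (4).* Let $p=2$ and $w=w_\ell$. On the support of $Lw^\varepsilon$ we have $w^\varepsilon_\tau=w^\varepsilon-\varepsilon=w+o(1)$. Moreover,
$$
\int_{\mathbb D^*}w^\varepsilon_\tau\,Lw^\varepsilon=\frac12\int_S(w_\tau^2-w_\theta^2)=\frac12\int_S\big(h_{K_\ell}^2-h_{K_\ell}'^2\big)=|K_\ell| .
$$
Taking $\zeta=w$ in (3.3), letting $\varepsilon\to0$, and using (4.2), we obtain
$$
|K_\ell|=\ell\bar w_\ell-\mathcal B_0(w_\ell,w_\ell). \tag{4.3}
$$

Let $\ell_1<\ell_2$, and set
$$
w_i=w_{\ell_i},\qquad N_i=\mathcal B_0(w_i,w_i)^{1/2},\qquad n_i=N_i/\ell_i,\qquad \alpha_i=|K_{\ell_i}|/\ell_i .
$$
By (4.3), $\bar w_i=\alpha_i+n_iN_i$. Minimality and the Cauchy–Schwarz inequality give
$$
\ell_i(\bar w_j-\bar w_i)\le\mathcal B_0(w_i,w_j-w_i)\le N_i(N_j-N_i).
$$
Using this for both orders of the indices, we find
$$
N_1(n_1-n_2)\le\alpha_2-\alpha_1\le N_2(n_1-n_2).
$$
If $n_2>n_1$, then $N_2>N_1$, and these two inequalities are incompatible. Hence $n_1\ge n_2$, and so $\alpha_2\ge\alpha_1$. The area is thus continuous and strictly increasing in $\ell$, with limits $0$ and $|\Omega|$. ∎

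## 5. Convexity of all solutions

In this section $p=2$, $K$ is an arbitrary solution of height $\Lambda$, and $D=\Omega\setminus K$. A component of $D$ not adjacent to $\partial\Omega$ would have $u\equiv\Lambda$, contrary to (1.1). Hence $D$ is connected and $0<u<\Lambda$ in $D$. We identify $\mathbb R^2$ with $\mathbb C$, so that $\nabla u$ is antiholomorphic.

### 5.1. Preliminary results.

**Lemma 5.1.** *We have $P<1$ in $D$. The set $K$ is a finite disjoint union of convex bodies $K_1,\dots,K_k$, whose boundaries are analytic with positive curvature. For some $t_1<\Lambda$ and all $t\in[t_1,\Lambda)$, the set $\{u=t\}$ consists of $k$ positively curved Jordan curves, one around each $K_j$.*

*Proof.* Let $d_0=\operatorname{dist}(K,\partial\Omega)$. The distance to $\partial\Omega$ is concave, so $u\le\Lambda\operatorname{dist}(\cdot,\partial\Omega)/d_0$. Following a shortest segment from $K$ to $\partial\Omega$ and using (1.1), we get $\Lambda/d_0\le1$.

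Extend $u$ by zero, and fix $\varepsilon>0$. For $|z|$ small, we then have
$$
u(x+z)-u(x)\le(1+\varepsilon)|z|
$$
whenever $x$ or $x+z$ lies outside $D$. By the maximum principle this holds for all $x$, so $P\le1$. The function $P$ is subharmonic by (1.2), and it is non-constant because $u$ is not affine. Hence $P<1$.

For $t_1$ close to $\Lambda$, the function $u$ has no critical points in $\{t_1\le u<\Lambda\}$. This set is therefore a finite union of annuli. Each has a conformal parametrization $f(t+i\sigma)$, periodic in $\sigma$, with $u\circ f=t$.

The harmonic function $\log|f'|=-\frac12\log P$ is positive and tends to $0$ as $t\to\Lambda$. By reflection, $f$ extends analytically across $\{t=\Lambda\}$. By Hopf's lemma,
$$
\partial_\sigma\arg f'=\partial_t\log|f'|<0
$$
there. After increasing $t_1$, the level curves and their limits as $t\to\Lambda$ thus have non-vanishing curvature. Their turning number is $\pm1$, so they are convex Jordan curves. By the minimum principle, $u>t$ inside each component of $\{u=t\}$. The description of $K$ follows. ∎

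Consider the closed form
$$
dZ=-(\nabla u)^2\,d\bar x=P\,dx-2\nabla u\,du. \tag{5.1}
$$
On $\partial K_j$ it equals $dx$, because $P=1$ there. So its periods vanish, and $Z$ is a single-valued antiholomorphic function on $D$.

**Lemma 5.2.** *The additive constant in $Z$ and a level $t_0\in(0,t_1)$ can be chosen so that the following holds. For $0<t\le t_0$, the set $\{u=t\}$ is a Jordan curve without critical points. On it, $\nu=-\nabla u/|\nabla u|$ satisfies $\langle x,\nu\rangle>0$ and $\langle Z,\nu\rangle>0$.*

*Proof.* Let $\varphi$ map the unit disc conformally onto $\Omega$. We use the following classical facts on convex maps [18, Chapters 3 and 6]:

- $\varphi'$ has finite non-zero radial limits almost everywhere;
- $\arg\varphi'$ is the Poisson integral of $\beta(\sigma)-\sigma$, where $\beta$ is non-decreasing and $\beta(\sigma+2\pi)=\beta(\sigma)+2\pi$;
- the outer normals to $\Omega$ at $\varphi(\mathrm e^{i\sigma})$ have angles in $J_\sigma=[\beta(\sigma^-),\beta(\sigma^+)]$, and all these angles occur.

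The function $u\circ\varphi$ extends harmonically across the unit circle. Near the circle its gradient is $-\mu(\zeta)\zeta$, where $\mu$ is continuous, and positive on the circle by Hopf's lemma. This gives the claim on the level sets. Moreover, $\nu$ is the direction of $\mu\zeta\varphi'$. Hence every cluster value of $\nu$ as $\zeta\to\mathrm e^{i\sigma}$ has its angle in $J_\sigma$.

Since $P<1$, the function $1/\varphi'$ is bounded near the circle. By (5.1),
$$
d(Z\circ\varphi)=-\frac{\mu^2\zeta^2}{\overline{\varphi'}}\,d\bar\zeta ,
$$
so $Z\circ\varphi$ is Lipschitz up to the circle. Its boundary values form a closed curve with velocity $\mu^2|\varphi'|^{-1}\,i\mathrm e^{i\beta(\sigma)}$ almost everywhere. This curve therefore bounds a convex body $G$. Every angle in $J_\sigma$ gives an outer normal to $G$ at the point of parameter $\sigma$.

Normalize $Z$ so that $0\in\operatorname{int}G$. Then all cluster values of $\langle x,\nu\rangle$ and $\langle Z,\nu\rangle$ at $\partial\Omega$ are positive, and the lemma follows. ∎

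Let $X:M\to\mathbb R^3$ be a smooth immersion of a closed surface, with unit normal $N$. A *filling* of $X$ is a compact $3$-manifold $B$ with $\partial B=M$, together with an immersion $\pi:B\to\mathbb R^3$ that extends $X$ and for which $N$ points inwards. We give $B$ the flat metric induced by $\pi$.

A *neck* is a straight segment in $B$ that joins two distinct points $x_1,x_2\in M$ and is orthogonal to $M$ at both, such that $(x_1,x_2)$ is a local minimum of $|X(x)-X(x')|$.

**Lemma 5.3.** *Let $(X_s,N_s)$, $s\in[s_0,s_1]$, be a smooth family of such immersions. Suppose that, for some $\delta>0$, no filling of any $X_s$ has a neck shorter than $\delta$. If $X_{s_1}$ has a filling, then so does $X_{s_0}$.*

The proof is given in Appendix A.

### 5.2. Proof of Theorem 1.3.

By Lemma 5.1, it suffices to show that $k=1$.

*Step 1. A family of minimal surfaces.* For $s>0$, define on $D$
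$$
Y_s=Z+s^2x,\qquad X_s=(Y_s,\,2su),\qquad N_s=\frac{(2s\nabla u,\;P-s^2)}{P+s^2}.
$$
By (5.1), $X_s$ is harmonic and conformal, with induced metric $(P+s^2)^2|dx|^2$ and unit normal $N_s$. It is thus a minimal immersion. No open piece of it is planar, since $\nabla u$ is not locally constant.

Along the level curves of $u$ we have $dY_s=(P+s^2)\,dx$. Hence, for $t\ge t_1$, each component of $\{u=t\}$ is mapped onto a convex Jordan curve. For $t\le t_0$, Lemma 5.2 gives $\langle Y_s,\nu\rangle>0$. The argument of $Y_s$ is then strictly monotone along $\{u=t\}$ and winds once, so the image is a star-shaped Jordan curve. In both cases, the horizontal part of $N_s$ points inside the curve.

Fix $0<t_0'<t_0$ and $t_1<t_1'<\Lambda$, and let $M_0=\{t_0'\le u\le t_1'\}$. We close $X_s|_{M_0}$ with one cap below and $k$ caps above. Each cap follows $X_s$ a little further, contracts its horizontal sections radially to small circles, and ends in a convex surface of revolution. This can be done smoothly in $s$.

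We obtain a smooth family of immersions of a closed surface $M\supseteq M_0$, still denoted by $X_s$. The part below height $2st_0$ is embedded, and so is each of the $k$ parts above height $2st_1$. Their horizontal sections are Jordan curves, except at the tips. We call these $k+1$ parts the *end pieces*.

As $s\to\infty$, the map $s^{-2}Y_s$ converges smoothly to the identity on compact subsets of $D$. Hence $X_s$ is an embedding of $M$ for $s$ large. It then has a filling, namely the region it encloses.

*Step 2. Every $X_s$ has a filling.* We first describe an arbitrary filling $B$ at heights below $2st_0$ or above $2st_1$. Apart from tips, a horizontal section of $B$ at such a height is a compact surface immersed in a plane. Each of its boundary curves has turning number one. By the Gauss–Bonnet theorem, the Euler characteristic of each component equals the number of its boundary curves, which is at least one. Therefore:

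$$
\text{each component of such a section is a disc, and } \pi \text{ is injective on it.} \tag{5.2}
$$

Injectivity holds because the boundary of the disc is embedded. In particular, at these heights $B$ is a disjoint union of solids, one for each end piece.

Fix an interval $[s_0,s_1]\subseteq(0,\infty)$. A sufficiently short neck with an endpoint outside the interior of $M_0$ lies in one of these solids. It would be a short normal chord of a single end piece. The end pieces form a compact family of embedded surfaces, so such necks have length at least some $\delta>0$.

There is no neck with both endpoints in the interior of $M_0$. Indeed, near the endpoints the two sheets would be minimal graphs $f_1<f_2$ over the plane orthogonal to the neck. The difference $f_2-f_1$ would have a local minimum, and so it would be constant by the strong maximum principle. All nearby parallel segments would then minimize the distance between the sheets, and hence be normal to them. The sheets would be planar, which is impossible.

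By Lemma 5.3 and Step 1, $X_s$ has a filling for every $s>0$.

*Step 3. Conclusion.* Suppose that $k\ge2$. The level sets $\{u=t_0\}$ and $\{u=t_1\}$ have different numbers of components, so $u$ has a critical point $x_0$ between them. If $\nabla u$ vanishes to order $m\ge1$ at $x_0$, then $Z-Z(x_0)$ vanishes to order $2m+1$, by (5.1).

Choose a small Jordan curve $\gamma$ around $x_0$ which $Z$ maps $2m+1$ times around a circle centred at $Z(x_0)$. We may assume that this circle avoids the images under $Z$ of the finitely many critical points of $u$. For $s$ small, the following two facts hold.

- **(a)** The curve $Y_s|_\gamma$ has winding number $\pm(2m+1)$ about $Z(x_0)$. In particular, it is not injective.
- **(b)** The set $Y_s(\gamma)$ is disjoint from $Y_s\big(M_0\cap\{P\le s^2\}\big)$.

Fix such an $s$ and a filling $B$ of $X_s$. At each $x\in\gamma$ the inner normal $N_s$ has positive vertical component. So the upward vertical ray from $x$ enters the interior of $B$.

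This ray cannot meet $\partial B$ at a height at most $2st_1'$. At a first such point, which would lie in $M_0$, the vertical component of $N_s$ would be non-positive. This means $P\le s^2$, contradicting (b). Hence the ray reaches the section of $B$ at height $2st_1'$, at a point $\Theta(x)$.

The map $\Theta$ is continuous. It is also injective, since $x$ is the first boundary point met when descending from $\Theta(x)$. The connected set $\Theta(\gamma)$ lies in one component of the section, so $\pi\circ\Theta$ is injective by (5.2). But $\pi\circ\Theta=(Y_s,2st_1')$, which contradicts (a). Therefore $k=1$. ∎

## Appendix A. Proof of Lemma 5.3

The first part of the argument is the usual estimate for the width of a collar; compare [14].

Choose $r_0<\delta/2$ smaller than all the radii of curvature of all the immersions $X_s$. Let $(B,\pi)$ be a filling of $X=X_s$. Denote by $E(x,r)$ the point at distance $r$ along the inward normal segment from $x\in M$, so that $\pi\circ E=X+rN$. We claim that $E$ is defined and injective on $M\times[0,r_0)$.

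Let $r_*\le r_0$ be maximal such that $E$ is defined and injective on $M\times[0,r_*)$, and suppose that $r_*<r_0$. Shortest paths to $\partial B$ are normal segments. Hence $\operatorname{dist}(E(x,r),\partial B)=r$ for $r<r_*$, and by continuity also for $r=r_*$. So $E$ extends slightly beyond $r_*$ as a local diffeomorphism. By maximality, there are points $x_1\ne x_2$ with $E(x_1,r_*)=E(x_2,r_*)=q$.

Let $V_1,V_2$ be small disjoint neighbourhoods of $x_1,x_2$. The collars $E(V_i\times[0,r_*))$ are disjoint, and near $q$ each is one side of a smooth surface through $q$. Hence $N(x_1)=-N(x_2)$, and the two normal segments form a single segment of length $2r_*$.

Suppose that $|X(x)-X(x')|<2r_*$ for some $(x,x')$ close to $(x_1,x_2)$. The midpoint of $X(x)$ and $X(x')$ is then close to $\pi(q)$, and at distance less than $r_*$ from both $X(V_1)$ and $X(V_2)$. Its lift near $q$ lies in both collars, which is impossible. The segment is therefore a neck of length $2r_*<\delta$. This contradiction proves the claim.

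Now fix a cut-off function $\chi$ that equals $1$ near $r=0$ and is supported in $[0,r_0)$. On the collar, replace $\pi$ by
$$
E(x,r)\longmapsto X_s(x)+rN_s(x)+\chi(r)\big(X_{s'}(x)-X_s(x)\big).
$$
This defines a filling of $X_{s'}$ whenever $|s'-s|\le\varepsilon$, where $\varepsilon>0$ depends only on the family and on $\chi$. Finitely many such steps lead from $s_1$ to $s_0$. ∎

## References

1. A. Acker, *Uniqueness and monotonicity of solutions for the interior Bernoulli free boundary problem in the convex, $n$-dimensional case*, Nonlinear Anal. 13 (1989).
2. A. Ambrosetti, G. Prodi, *On the inversion of some differentiable mappings with singularities between Banach spaces*, Ann. Mat. Pura Appl. 93 (1972).
3. C. A. Antonini, G. Ciraolo, M. Gatti, *On the anisotropic critical $p$-Laplace equation: classification, decomposition, and stability results*, arXiv:2604.13758.
4. D. Bartolucci, P. Cosentino, R. Dutta, P.-D. Thizy, *Uniqueness of positive solutions of the planar Lane–Emden equation on bounded convex domains*, arXiv:2612.01713.
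5. C. Bianchini, P. Salani, *Concavity properties for elliptic free boundary problems*, Nonlinear Anal. 71 (2009).
6. H. Brezis, G. Stampacchia, *The hodograph method in fluid-dynamics in the light of variational inequalities*, Arch. Rational Mech. Anal. 61 (1976).
7. P. Cardaliaguet, R. Tahraoui, *Some uniqueness results for Bernoulli interior free-boundary problems in convex domains*, Electron. J. Differential Equations (2002), no. 102.
8. H.-G. Chen, P. Luo, S. Peng, F. Zhong, Y. Zhou, *Uniqueness of positive solutions of the Lane–Emden equation in smooth convex planar domains*, arXiv:2611.39692.
9. M. Flucher, M. Rumpf, *Bernoulli's free-boundary problem, qualitative theory and numerical approximation*, J. Reine Angew. Math. 486 (1997).
10. J. Heinonen, T. Kilpeläinen, O. Martio, *Nonlinear Potential Theory of Degenerate Elliptic Equations*, Oxford University Press, 1993.
11. A. Henrot, M. Onodera, *Hyperbolic solutions to Bernoulli's free boundary problem*, Arch. Ration. Mech. Anal. 240 (2021).
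12. A. Henrot, H. Shahgholian, *Convexity of free boundaries with Bernoulli type boundary condition*, Nonlinear Anal. 28 (1997).
13. A. Henrot, H. Shahgholian, *Existence of classical solutions to a free boundary problem for the $p$-Laplace operator: (II) the interior convex case*, Indiana Univ. Math. J. 49 (2000).
14. R. Howard, *Blaschke's rolling theorem for manifolds with boundary*, Manuscripta Math. 99 (1999).
15. J. L. Lewis, *Capacitary functions in convex rings*, Arch. Rational Mech. Anal. 66 (1977).
16. F. J. López, A. Ros, *On embedded complete minimal surfaces of genus zero*, J. Differential Geom. 33 (1991).
17. W. H. Meeks III, B. White, *Minimal surfaces bounded by convex curves in parallel planes*, Comment. Math. Helv. 66 (1991).
18. Ch. Pommerenke, *Boundary Behaviour of Conformal Maps*, Springer, 1992.
19. A. Ros, *Embedded minimal surfaces: forces, topology and symmetries*, Calc. Var. Partial Differential Equations 4 (1996).
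20. M. Traizet, *Classification of the solutions to an overdetermined elliptic problem in the plane*, Geom. Funct. Anal. 24 (2014).
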